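\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\Bun{{\rm Bun}}\def\Gr{{\rm Gr}}\def\GL{{\rm GL}}\def\IC{{\rm IC}}
\def\Eis{{\rm Eis}}\def\Par{{\rm Par}}\def\Hck{{\rm Hck}}
\def\RHom{{\rm RHom}}\def\End{{\rm End}}\def\av{{\rm av}}\def\ren{{\rm ren}}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Ind}{Ind}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\DD{{\mathbb D}}
\def\E{{\mathcal E}}\def\C{{\mathcal C}}\def\D{{\mathcal D}}\def\one{{\mathbf 1}}
\def\fl#1{\lfloor #1\rfloor}\def\ce#1{\lceil #1\rceil}

\begin{document}

\title{On the singularities of Newton strata in $\Bun_G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
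We study the closures of Newton strata in the stack of $G$-bundles on the Fargues--Fontaine curve, for any reductive group $G$ over a $p$-adic field. Our first main result computes the $\ell$-adic cohomology of the link of any stratum in any other, in each degree and as a representation of the automorphism group. The second identifies the intersection complex of a closed Newton stratum with the direct image of the constant sheaf on a stack of parabolic bundles, and gives all of its stalks. As applications, we determine the rationally smooth locus of every closed Newton stratum, and compute the intersection cohomology of closed Newton strata in the $B_{\rm dR}^+$-Grassmannian.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a finite extension $F$ of $\Q_p$, and let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve. By \cite{Far}, its points are the elements of Kottwitz's set $B(G)$. Each $b\in B(G)$ defines a locally closed Newton stratum $i_b:\Bun_G^b\to\Bun_G$. Viehmann \cite[Thm.~1.1]{Vie} proved that the closure of this stratum is the union of the strata for $b'\geq b$. Thus the order on $B(G)$ plays the role of the Bruhat order.

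For Schubert varieties, the next question is how singular the closures are, and the answer is given by the Kazhdan--Lusztig polynomials. For $\Bun_G$, this question is also the first case of a basic problem in the geometrization of the local Langlands correspondence \cite{FS}. Let $\Lambda=\overline\Q_\ell$ with $\ell\neq p$. The category of $\Lambda$-sheaves on $\Bun_G$ is glued from the categories of smooth representations of the groups $G_b(F)$ along the derived functors $i_{b'}^*i_{b*}$. The complex $i_{b'}^*i_{b*}\Lambda$ is the cohomology of the link of $b'$ in the stratum $b$, and the closure relations say when it is non-zero. In this paper we compute this complex, and the stalks of the intersection complex of the closure of $\Bun_G^b$, for all $G$, $b$ and $b'$.

The problem only depends on the quasi-split inner form of the adjoint group, see Section \ref{secad}. We therefore assume that $G$ is adjoint and quasi-split. Let $T\subset B$ be a maximal torus and a Borel subgroup. Let $\Delta$ be the set of simple relative roots, $W$ the relative Weyl group, and $\Gamma$ the absolute Galois group of $F$. For $\alpha\in\Delta$ let $e_\alpha$ be the average of the simple absolute coroots above $\alpha$. We write elements of $\mathfrak a=X_*(T)^\Gamma_\Q$ as $x=\sum x_\alpha e_\alpha$, and $x\leq y$ means $x_\alpha\leq y_\alpha$ for all $\alpha$. Averaging identifies $X=X_*(T)_\Gamma$ with a lattice in $\mathfrak a$. The connected components of $\Bun_G$ correspond to the cosets $c$ of $\bigoplus\Z e_\alpha$ in $X$.

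Fix such a coset $c$. We call a coordinate $x_\alpha$ \emph{integral} if it is the $\alpha$-coordinate of an element of $c$, and denote by $\fl{x_\alpha}\leq x_\alpha\leq\ce{x_\alpha}$ the nearest integral values. We call $\alpha$ a \emph{peak} of $\xi\in\mathfrak a$ if $\langle\alpha,\xi\rangle>0$, and a \emph{valley} if $\langle\alpha,\xi\rangle<0$. A \emph{polygon} is an element $\xi$ whose coordinates at all peaks and valleys are integral. The dominant polygons are the Harder--Narasimhan polygons of the points of the component. For vector bundles, the other polygons arise by listing the stable summands in an arbitrary order.

Let $b,b'$ be points of this component, with Harder--Narasimhan polygons $\nu,\nu'$. Let $R$ be the set of peaks of $\nu$. We say that a polygon $\xi\in W\nu'$ is \emph{adapted to $\nu$} if the following conditions hold.
\begin{enumerate}
\item[(a)] For $\alpha\in R$ we have $\xi_\alpha\geq\nu_\alpha$, with equality if $\alpha$ is a valley of $\xi$.
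\item[(b)] For $\alpha\notin R$ we have $\xi_\alpha\geq\nu_\alpha$ if $\alpha$ is a peak of $\xi$, and $\xi_\alpha<\nu_\alpha$ if it is a valley.
\end{enumerate}
For a real number $t$ let $h(t)=\max(0,\fl t+\ce t-1)$, with the usual rounding. We put
$$k(\xi)=\#\{\alpha\in R\mid \xi_\alpha>\nu_\alpha\},\qquad d(\xi)=\langle2\rho,\nu'-\xi\rangle-\sum_{\alpha\in\Delta}h(\ce{\nu_\alpha}-\xi_\alpha).$$

The polygon $\xi$ determines a parabolic subgroup $Q_\xi$ of $G_{b'}(F)$ with Levi factor $J_\xi$, see Section \ref{secnot}. The standard parabolic subgroups $Q_K$ of $J_\xi$ are indexed by the subsets $K$ of
$$I_\xi=\{\alpha\in\Delta\mid\langle\alpha,\xi\rangle=0\text{ and }\xi_\alpha\text{ is integral}\}.$$
For $K\subseteq K'\subseteq I_\xi$ let
$$v_K^{K'}=C^\infty(J_\xi/Q_K,\Lambda)\Big/\sum_{\alpha\in I_\xi\setminus K'}C^\infty(J_\xi/Q_{K\cup\{\alpha\}},\Lambda).$$
For $K=K'$ this is a generalized Steinberg representation. If $\xi$ is adapted to $\nu$, we take $K'=\{\alpha\in I_\xi\mid\xi_\alpha\geq\nu_\alpha\}$ and $K=K'\setminus\{\alpha\in R\mid\xi_\alpha=\nu_\alpha\}$, and define
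$$\pi_\xi=\Ind_{Q_\xi}^{G_{b'}(F)}\bigl(v_K^{K'}\otimes|\gamma_\xi|\bigr).$$
Here the induction is not normalized, and $\gamma_\xi$ is the sum of the negative absolute roots $\gamma$ with $\langle\gamma,\xi\rangle>0$.

\begin{thm}\label{thm1}
For all $b,b'$ as above and all $i$ there is an isomorphism of representations of $G_{b'}(F)$
$$H^i(i_{b'}^*i_{b*}\Lambda)\cong\bigoplus_\xi\ \pi_\xi\otimes\textstyle\bigwedge^{i-d(\xi)}\bigl(\Lambda^{k(\xi)}\bigr),$$
where $\xi$ runs through the polygons in $W\nu'$ that are adapted to $\nu$.
\end{thm}

If $b\leq b'$, then $\nu'$ itself is adapted to $\nu$ and contributes in degree $0$. The non-vanishing of this one term is the closure relation of \cite{Vie}.

Let $\IC_b$ be the intermediate extension of the constant sheaf on $\Bun_G^b$, shifted so that its restriction to this stratum lies in degree $0$. Let $P$ be the standard parabolic subgroup defined by $\nu$. Let $\Bun_P^\nu$ be the connected component of $\Bun_P$ containing the canonical reduction of $\E_b$, and let $\mathfrak p:\Bun_P^\nu\to\Bun_G$ be the natural map. In general $\mathfrak p$ is not proper. Nevertheless, it computes the intersection complex in the way a small resolution would.

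\begin{thm}\label{thm2}
We have $\IC_b\cong\mathfrak p_*\Lambda$. For every $b'$ in the component of $b$,
$$H^i(i_{b'}^*\IC_b)\cong\bigoplus_{\xi\geq\nu}\ \pi_\xi\otimes\textstyle\bigwedge^{i-\langle2\rho,\nu'-\xi\rangle}\bigl(\Lambda^{k(\xi)}\bigr),$$
where the sum is over those polygons of Theorem \ref{thm1} that satisfy $\xi\geq\nu$.
\end{thm}

In particular, parity vanishing fails as soon as $\nu'$ passes strictly above a breakpoint of $\nu$. The rationally smooth locus is described by a condition of Hodge--Newton type.

\begin{cor}\label{corsm}
Let $b\leq b'$. Then $i_{b'}^*\IC_b\cong\Lambda$ if and only if every peak $\alpha$ of $\nu$ is a peak of $\nu'$ with $\nu'_\alpha=\nu_\alpha$.
\end{cor}

\begin{ex}
Let $\E_b=\mathcal O(d)\oplus\mathcal O(-d)$ and $\E_{b'}=\mathcal O(e)\oplus\mathcal O(-e)$ with $0\leq d<e$. If $d=0$, the link has one-dimensional cohomology in degrees $0$ and $2e+1$. If $d>0$, it has the cohomology of a circle, whatever the codimension, and $\IC_b=i_{b*}\Lambda$.

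For $\E_b=\mathcal O(\frac12)\oplus\mathcal O$ and $\E_{b'}=\mathcal O(2)\oplus\mathcal O\oplus\mathcal O(-1)$, the polygons in Theorem \ref{thm2} have slopes $(2,0,-1)$ and $(2,-1,0)$. The first contributes the trivial character in degrees $0$ and $1$, and the second a non-trivial character in degree $2$.
\end{ex}

Our second topic concerns the Newton strata in the $B_{\rm dR}^+$-Grassmannian, for which we use the conventions of \cite[3.1]{Vie}. Let $b_0$ be basic, let $\mu$ be a dominant cocharacter, and let $C$ be a complete algebraically closed extension of $F$. Let ${\rm BL}:\Gr_{G,\leq\mu,C}\to\Bun_G$ be the Beauville--Laszlo map $x\mapsto\E_{b_0,x}$, and let $b$ lie in the component containing its image. We define the intersection cohomology of the closed Newton stratum for $b$ as
$$IH^*(\mu,b_0,b)=H^*(\Gr_{G,\leq\mu,C},{\rm BL}^*\IC_b\otimes\IC_\mu).$$
Here $\IC_\mu$ is the intersection complex of $\Gr_{G,\leq\mu}$, again placed in degree $0$ on the open cell. It is constant if $\mu$ is minuscule. Let $V_\mu$ be the representation of $\hat G$ of highest weight $\mu$. We use the same letter for a weight of $V_\mu$ and for its image in $X$.

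\begin{thm}\label{thm3}
As representations of $G_{b_0}(F)$,
$$IH^i(\mu,b_0,b)\cong\bigoplus_\lambda V_\mu(\lambda)\otimes C^\infty(G_{b_0}(F)/Q(\lambda),\Lambda)\otimes\textstyle\bigwedge^{i-\langle2\rho,\mu-\lambda\rangle}\bigl(\Lambda^{k(\lambda)}\bigr).$$
The sum is over the weights with $\lambda_\alpha\geq\nu_\alpha$ for all $\alpha\in R$, and $k(\lambda)$ is the number of strict inequalities among these. The standard parabolic subgroup $Q(\lambda)$ is obtained by omitting the $\alpha\in R$ with $\lambda_\alpha=\nu_\alpha$.
\end{thm}

Several general results on the gluing functors are available. Hamann, Hansen and Scholze \cite{HHS} prove finiteness theorems for them, and Hamann and Imai \cite{HI} compute the dualizing complexes of the strata. The perverse sheaves $\IC_b$ are a special case of those considered by Hansen \cite[1.2]{Han}. For $L$-parameters that are generic in a suitable sense the gluing is trivial in many cases, see \cite{Ham}, \cite{Ngu}, \cite{Zou} and \cite{GHILZ}. The constant sheaf has the parameter of the trivial representation, which is as far from generic as possible. The coherent sheaves that are expected to correspond to generalized Steinberg representations appear in \cite{Hel}, in the greatest detail for $\GL_2$, and that picture motivated Theorem \ref{thmkey} below. To our knowledge, no general formula for the links or for the stalks of $\IC_b$ was known. The shape of our formulas recalls Orlik's computation of the cohomology of the weakly admissible locus \cite{Or1}. The passage from Theorem \ref{thm1} to Theorem \ref{thm2} recalls the weight truncation of Goresky, Harder and MacPherson \cite{GHM}. We do not compute the gluing functors on arbitrary representations, and we only consider coefficients of characteristic zero.

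The proof does not analyze the links directly. At the parameter of the trivial representation, every Hecke operator splits into invertible functors $\tau_\lambda$ for $\lambda\in X$. Such functors were used for generic parameters in \cite{Ngu} and \cite{Zou}. Our main step is Theorem \ref{thmkey}: the generalized Steinberg representations of all the groups $G_b(F)$ with $b$ basic form, up to shift, part of a single orbit under the $\tau_\lambda$. We deduce this from the fact that the constant sheaf is fixed by $\tau_\lambda$ up to shift. A stalk or costalk at any point can then be translated to the trivial bundle, where it becomes a Jacquet module. No form of the categorical local Langlands conjecture is assumed.

\section{Background}

\subsection{Notation}\label{secnot}
We identify $\Lambda$ with $\mathbb C$, which fixes square roots of positive characters. Levi and parabolic subgroups of $G$ are defined over $F$ and contain $T$. For a parabolic subgroup $P$ let $\bar P$ be its opposite, and let $\delta_P$ be the absolute value of the sum of the roots in its unipotent radical. A standard Levi subgroup $L$ has simple roots $\Delta_L$, half sum of positive roots $\rho_L$, and standard parabolic subgroup $P_L$. For $E\subseteq\Delta$ let $e_E=\sum_{\alpha\in E}e_\alpha$. We have $\langle2\rho,e_\alpha\rangle=2$.

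We fix a $W$-invariant scalar product on $\mathfrak a$. Then $(e_\alpha,\cdot)$ is a positive multiple of $\alpha$, and $(e_\alpha,e_\beta)\leq0$ for $\alpha\neq\beta$. For a Levi subgroup $M$ let $\av_M$ be the orthogonal projection to the elements that are central in $M$. If $M$ is standard, it only changes the coordinates in $\Delta_M$.

We index bundles by their degrees and slopes. Thus the polygon of $b$ is the vector denoted $\nu_b^*$ in \cite{Vie}, and $T$-bundles are classified by their degree in $X$. For $m\in X$ let $\Bun_M^m$ be the connected component of $\Bun_M$ containing the $T$-bundle of degree $m$. Every component is of this form and contains a unique semistable bundle, whose slope vector is $\av_M(m)$, see \cite[IV.1.23]{FS}. We often use the comparison theorem for the canonical reduction, compare \cite[3.3.1]{Vie}. Let $M\subseteq L$ be standard, and consider an $L$-bundle with Harder--Narasimhan vector $\zeta$. If it has a reduction to $P_M\cap L$ whose $M$-bundle lies in $\Bun_M^m$, then
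\begin{equation}\label{eqhn}
m_\alpha\leq\zeta_\alpha\quad\text{for all }\alpha\notin\Delta_M.
\end{equation}
By symmetry, a reduction of the trivial bundle to $\bar P_M$ satisfies $m_\alpha\geq0$ for these $\alpha$.

A polygon is always considered together with its coset $c$. Let $\xi$ be a polygon, and let $N_\xi$ be the set of $\alpha$ such that $\xi_\alpha$ is not integral. Rounding all coordinates gives elements $\fl\xi$ and $\ce\xi=\fl\xi+e_{N_\xi}$ of $c$. Let $L_\xi$ be the standard Levi subgroup with simple roots $N_\xi\sqcup I_\xi$. Let $L\subseteq L_\xi$ be standard with $N_\xi\subseteq\Delta_L$. The semistable bundle in $\Bun_L^{\fl\xi}$ has slope vector $\xi$. We denote its automorphism group by $J_\xi^L$, and the open immersion of its stratum by $j_\xi$. For the trivial $L$-bundle we write $j_1$ instead.

This semistable bundle has a reduction with the same slope vector to a smaller standard Levi subgroup $L'$ if and only if $N_\xi\subseteq\Delta_{L'}$. Thus the $J_\xi^{L'}$ are the standard Levi subgroups of $J_\xi^L$, and the simple roots of $J_\xi^L$ are indexed by $\Delta_L\setminus N_\xi$. A parabolic subgroup of $L$ with Levi factor $L'$ defines one of $J_\xi^L$, which we denote by the same letter. We put $J_\xi=J_\xi^{L_\xi}$.

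Let $M_\xi\supseteq L_\xi$ be the centralizer of $\xi$, and let $P_\xi=M_\xi U_\xi$ be the parabolic subgroup for which $\xi$ is dominant. The $G$-bundle induced by the above $L_\xi$-bundle is the point $b$ of the component $c$ whose polygon lies in $W\xi$. The automorphism group of the induced $M_\xi$-bundle is $G_b(F)$. We let $Q_\xi=P_{L_\xi}\cap M_\xi$, and also view it as a parabolic subgroup of $G_b(F)$ with Levi factor $J_\xi$.

\begin{lemma}\label{lemcomb}
\begin{enumerate}
\item Let $x\in\mathfrak a$. If for each $\alpha$ we have $x_\alpha\geq0$ or $\langle\alpha,x\rangle\geq0$, then $x\geq0$.
\item For a polygon $\xi$ we have $\langle2\rho,\xi-\fl\xi\rangle=|N_\xi|$. Equivalently, $\langle2\rho,\xi\rangle=\sum_\alpha(\fl{\xi_\alpha}+\ce{\xi_\alpha})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $x=x^+-x^-$ with $x^\pm\geq0$ of disjoint support. Then $0\leq(x,x^-)\leq-(x^-,x^-)$, which proves (1).

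For (2) let $y=\xi-\fl\xi$, and let $w$ be the longest element of the Weyl group of $N_\xi$. It fixes $\xi$ and preserves $c$, so $wy-y\in\bigoplus\Z e_\alpha$. The coordinates of $y$ at $N_\xi$ lie in $(0,1)$, and $-w$ permutes the $e_\alpha$ with $\alpha\in N_\xi$. Hence $wy=y-e_{N_\xi}$ and $\langle2\rho,wy\rangle=-\langle2\rho,y\rangle$.
\end{proof}

\subsection{Adjoint quotients and inner forms}\label{secad}
Let $G'$ be any connected reductive group over $F$, and let $G$ be the quasi-split inner form of $G'_{\rm ad}$. The map $\Bun_{G'}\to\Bun_{G'_{\rm ad}}\cong\Bun_G$ of \cite[3.2]{Vie} sends the strata of a component bijectively to the strata of a component. It is cohomologically smooth. Indeed, on the smooth charts $\mathcal M_b$ of \cite[V.3]{FS} it is a base change of $[*/G'_b(F)]\to[*/G_b(F)]$, and $G'_b(F)\to G_b(F)$ has open image. Thus on each component, $i_{b*}\Lambda$ and $\IC_b$ for $G'$ are the pullbacks of the corresponding sheaves for $G$. Their stalks are obtained by restriction along $G'_{b'}(F)\to G_{b'}(F)$.

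\subsection{Sheaves on $\Bun_G$}\label{secsheaves}
As in \cite{HHS}, we use the six functor formalism obtained from \cite{Sch} by base change to $\Lambda$. On $\Bun_G$ it gives the category of \cite{FS}, and $D(\Bun_G^b)$ is the derived category of smooth representations of $G_b(F)$. All functors are derived. We write $\ind_P$ and $r_P$ for normalized parabolic induction and Jacquet modules.

The functor $i_b^*$ has a left adjoint $i_{b\sharp}$, whose values are supported on the strata $\leq b$. The functor $i_b^!$ preserves compact objects and ULA objects, see \cite[Thm.~1.3.1]{HHS}. Let $\nu$ be the polygon of $b$ and $d_b=\langle2\rho,\nu\rangle$. Following \cite[1.1]{Han} we put
$$i^\ren_{b?}(\sigma)=i_{b?}(\sigma\otimes\delta_{P_\nu}^{1/2})[-d_b],\qquad i_b^{?\ren}A=i_b^?A\otimes\delta_{P_\nu}^{-1/2}[d_b].$$
On ULA objects, Verdier duality $\DD$ and smooth duality exchange $i_{b!}^\ren$ with $i_{b*}^\ren$, and $i_b^{*\ren}$ with $i_b^{!\ren}$, by \cite{HI} and \cite[Prop.~1.1.4]{Han}. A sheaf $A$ is perverse if all $i_b^{*\ren}A$ lie in degrees $\leq0$ and all $i_b^{!\ren}A$ lie in degrees $\geq0$.

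Let $M\subseteq M'$ be Levi subgroups, and let $P$ be a parabolic subgroup of $M'$ with Levi factor $M$. We view $\delta_P$ as a local system on $\Bun_M$. Using $\Bun_M\overset{\mathfrak q}\leftarrow\Bun_P\overset{\mathfrak p}\to\Bun_{M'}$ one defines
$$\Eis_P(A)=\mathfrak p_!\mathfrak q^*(A\otimes\delta_P^{1/2})[\dim\Bun_P].$$
These functors are transitive. They map ULA sheaves on one component to ULA sheaves, and Verdier duality turns them into the same functors with $\mathfrak p_*$ in place of $\mathfrak p_!$, see \cite[Thm.~1.2.1]{HHS}. Let $j$ be the inclusion of a semistable stratum of $\Bun_M$ with slope vector $x$, and let $b\in B(M')$ be its image. By \cite[2.2, Cor.~2.2.5]{HHS},
\begin{equation}\label{eqeis}
\Eis_P\circ j_!\cong\begin{cases}
i_{b!}\circ\ind_P&\text{if $x$ is central in $M'$,}\\
i_{b!}^\ren&\text{if $x$ is strictly $P$-dominant,}\\
i_{b\sharp}^\ren&\text{if $x$ is strictly $\bar P$-dominant.}
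\end{cases}
\end{equation}

Let $\Par_M$ be the stack of $L$-parameters of $M$. By \cite[Ch.~X]{FS}, its perfect complexes act on $D(\Bun_M)$. The vector bundle associated with a representation $V$ of $\hat M$ acts as the Hecke operator $T_V$, compatibly with the Weil group. Functions on $\Par_M$ act by excursion operators. We choose the sign of the identification $X^*(\hat T)=X_*(T)$ such that on $\Bun_T$, the operator $T_\lambda$ raises the degree by $\lambda$.

\subsection{Generalized Steinberg representations}
Let $J=J_\xi^L$ be as in Section \ref{secnot}, and let $I=\Delta_L\setminus N_\xi$. For $K\subseteq K'\subseteq I$ we define $v_K^{K'}$ as in the introduction, and put
$$u_K^{K'}=v_K^{K'}\otimes\delta_{P_L}^{-1/2},\qquad u_K=u_K^K.$$
Thus $u_I$ is a character, and $u_\emptyset$ is a twist of the Steinberg representation. Let $L_0$ be the standard Levi subgroup with simple roots $N_\xi$. Let $\chi$ be the character $\delta_{P_{L_0}}^{-1/2}$ of the minimal Levi subgroup $J_0=J_\xi^{L_0}$. The $u_K$ are irreducible and pairwise distinct. They are the constituents of the principal series of $\chi$, each with multiplicity one, see \cite[X.4]{BW}. The constituents of $u_K^{K'}$ are the $u_E$ with $K\subseteq E\subseteq K'$. For an adjoint group, a generalized Steinberg representation has no self-extensions of positive degree, by \cite[Thm.~1]{Or2}.

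Let $P$ be any parabolic subgroup of $J$ whose Levi factor is standard, with simple roots $I'$. We denote by $P^+$ the set of $\alpha\in I\setminus I'$ that are roots of $P$. For fixed $I'$, every subset of $I\setminus I'$ occurs in this way.

\begin{lemma}\label{lemst}
\begin{enumerate}
\item The summand of $r_Pu_K$ with cuspidal support $\chi$ is $u_{K\cap I'}$ if $K\setminus I'=P^+$, and is zero otherwise.
\item For $K\subseteq I'$, the constituents of $\ind_Pu_K$ are the $u_{K\cup E}$ with $E\subseteq I\setminus I'$. The socle is $u_{K\cup P^+}$ and the cosocle is $u_{K\cup\bar P^+}$.
\item A representation whose constituents are distinct $u_E$ and whose socle is irreducible is determined by its socle and its constituents. The same holds with the cosocle.
\end{enumerate}
\end{lemma}
\begin{proof}
The character $\chi$ is regular. Let $P$ be minimal. By the geometric lemma, $\chi$ occurs in $r_Pu_K^I$ if and only if $K\subseteq P^+$, and then it occurs once. Since $r_P$ is exact, this proves (1) for minimal $P$. The general case follows by transitivity.

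The socle and cosocle in (2) are given by (1) and the two adjunctions. The constituents of $\ind_Pu_K$ do not depend on $P$, so all $u_{K\cup E}$ occur. By multiplicity one in the principal series there are no others.

In (3) let $u_K$ be the socle, and choose $P$ minimal with $P^+=K$. By (1) and Frobenius reciprocity, the representation embeds into $\ind_P\chi$. A subrepresentation of a multiplicity free representation is determined by its constituents. The other case is dual.
\end{proof}

The next lemma is a variant of a theorem of Rodier \cite{Rod}, with the same proof. Let $\mathcal B_\xi\subset D(J_\xi)$ be the triangulated subcategory generated by the $u_K$.

\begin{lemma}\label{lemrod}
Let $b$ have polygon $\nu$, and let $\xi\in W\nu$ be a polygon. Then $\ind_{Q_\xi}:\mathcal B_\xi\to D(G_b(F))$ is fully faithful. The representations $\sigma_{\xi,K}=\ind_{Q_\xi}u_K$ for $K\subseteq I_\xi$ are the irreducible representations of $G_b(F)$ with cuspidal support $(J_0,\chi)$. Different $\xi$ have different cuspidal supports.
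\end{lemma}
\begin{proof}
The exponent of $\chi$ is $\rho_{L_0}-\rho$. The Weyl group of $(G_b(F),J_0)$ is represented by elements of the absolute Weyl group of $M_\xi$ that fix $\rho_{L_0}$. Since $\rho$ is regular, so is $\chi$. Full faithfulness follows from the geometric lemma. Write $\nu=w\xi$. Subtracting $\rho_{L_0}$ from the exponent, we recover from the cuspidal support the orbit of $w\rho$ under the absolute Weyl group of $M_\nu$. This orbit determines $\xi=w^{-1}\nu$.

Let $J_1\supset J_0$ be a Levi subgroup of $G_b(F)$ of semisimple rank one. Over $\overline F$ it corresponds to a Levi subgroup $L_1$ of $M_\xi$. Assume that the principal series of $J_1$ associated with $\chi$ is reducible. By \cite[Thm.~3.1, Prop.~3.5]{Cas}, a regular positive unramified character in rank one has this property only if its principal series has a one-dimensional constituent. Thus modulo characters of $L_1$, the vector $\rho$ is Weyl conjugate to the half sum of the roots of $B\cap L_1$. Both are dominant for $B\cap L_1$, so they agree on the coroots of $L_1$. Hence the simple roots of $L_1$ are simple in $G$. This means that $J_1$ is the Levi subgroup of $J_\xi$ associated with some $\alpha\in I_\xi$.

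Consequently, for minimal parabolic subgroups $Q\supset J_0$ of $G_b(F)$, the representation $\ind_Q\chi$ only depends on which elements of $I_\xi$ are roots of $Q$. Each irreducible representation with cuspidal support $\chi$ is the socle of some $\ind_Q\chi$, and has multiplicity one. Thus the principal series has length at most $2^{|I_\xi|}$, and its $2^{|I_\xi|}$ subquotients $\sigma_{\xi,K}$ are irreducible.
\end{proof}

\section{Translation functors}

\subsection{Hecke operators and parabolic reductions}
The following lemma is the analogue of a construction of Braverman and Gaitsgory \cite{BG}. For Borel subgroups it is proved in \cite[\S6]{Ham}, and a general compatibility is announced in \cite{HHS}. We include the short argument.

\begin{lemma}\label{lemfil}
Let $P\subseteq M'$ be a parabolic subgroup with Levi factor $M$. Let $\Sigma$ be a finite set and $V$ a representation of $({}^LM')^\Sigma$. Then $T_V\circ\Eis_P$ has a finite $W_F^\Sigma$-equivariant filtration, natural in $V$ and compatible with fusion. Its graded pieces are the $\Eis_P\circ T_{V_\theta}$, where $V_\theta$ runs through the weight spaces of the diagonal $Z(\hat M)^\Gamma$. In particular, $\Eis_P$ is compatible with excursion operators via $\Par_M\to\Par_{M'}$.
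\end{lemma}
\begin{proof}
Let $\Hck_{M'}$ be the stack of modifications $\E_1\dashrightarrow\E_2$ with legs indexed by $\Sigma$. By base change, $T_V\Eis_P(A)$ is a direct image with compact support from the stack of such modifications together with a reduction of $\E_1$ to $P$. The map $\Gr_P\to\Gr_{M'}$ is bijective on points, and it is a locally closed immersion on each part of fixed degree, by \cite[VI.3]{FS}. Thus our stack is stratified by the open and closed substacks of $\Hck_P$ on which the total change of degree is a given $\theta\in\pi_1(M)_\Gamma$. Only finitely many of them meet the support of the Satake sheaf of $V$, and excision gives the filtration.

On a stratum, we factor the map given by $\E_2$ as
$$\Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P\to\Bun_P\to\Bun_{M'},$$
omitting the legs from the notation. The first map is a twisted form of $\Gr_P\to\Gr_M$. The direct image of the Satake sheaf along it is the constant term. By \cite[VI.7, VI.9, VI.11]{FS}, this is the Satake sheaf of $V|_{({}^LM)^\Sigma}$ up to a shift and a cyclotomic twist, compatibly with fusion. The shift and the twist are cancelled by those in the definition of $\Eis_P$, as in \cite[IX.7]{FS}. Base change now identifies the graded pieces.

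An excursion operator on $\Eis_P(A)$ is a composition of filtered maps whose source and target are concentrated in $\theta=0$. It can therefore be computed on this graded piece.
\end{proof}

\subsection{The parameter of the trivial representation}
Let $\varphi:W_F\to{}^LT$ be the parameter of $\delta_B^{-1/2}$. We view it as a parameter of every Levi subgroup $M$. Let $\mathfrak m$ be the ideal of functions on $\Par_M$ that vanish at $\varphi$. Let $\D_M\subset D(\Bun_M)$ be the thick subcategory of objects killed by a power of $\mathfrak m$. It is stable under Hecke operators and under the functors $i_{b!}i_b^*$. By Lemma \ref{lemfil}, $\Eis_P$ maps $\D_M$ to $\D_{M'}$.

\begin{prop}\label{proptau}
There are exact autoequivalences $\tau_\lambda$ of $\D_M$, for $\lambda\in X$, with $\tau_\lambda\tau_{\lambda'}\cong\tau_{\lambda+\lambda'}$ and with the following properties.
\begin{enumerate}
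\item For each representation $V$ of $\hat M$ we have $T_V\cong\bigoplus_{\lambda}V(\lambda)\otimes\tau_\lambda$ on $\D_M$.
\item For each parabolic subgroup $P\subseteq M'$ with Levi factor $M$ we have $\tau_\lambda\circ\Eis_P\cong\Eis_P\circ\tau_\lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal Z$ be the ring of functions on the component of $\Par_M$ containing $\varphi$. Let $\mathcal Y$ be the base change of this component to the $\mathfrak m$-adic completion $\hat{\mathcal Z}$. Completion does not change $\mathfrak m$-power torsion objects, so the perfect complexes on $\mathcal Y$ act on $\D_M$.

Let ${\rm Fr}$ be a Frobenius element in the Weil group of the splitting field of $G$. Then $t=\varphi({\rm Fr})\in\hat T$ is of the form $2\rho(a)$ for a positive real number $a\neq1$. Thus $t$ is strongly regular, and the centralizer of $\varphi$ is $\hat T^\Gamma$. Evaluation at ${\rm Fr}$ defines a map from ${\rm Spec}\,\hat{\mathcal Z}$ to the quotient of $\hat T$ by the Weyl group of $\hat M$. It has a unique lift to $\hat T$ that sends the closed point to $t$. The lift takes values in the strongly regular locus, and hence defines a reduction to $\hat T$ of the tautological $\hat M$-torsor on $\mathcal Y$.

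We obtain line bundles $\mathcal L_\lambda$ on $\mathcal Y$ for $\lambda\in X^*(\hat T)$, and the vector bundle of $V$ is $\bigoplus V(\lambda)\otimes\mathcal L_\lambda$. On the summand for $\lambda$, the element ${\rm Fr}$ acts by a function congruent to $\lambda(t)$ modulo $\mathfrak m$. If $\lambda$ maps to $0$ in $X=X^*(\hat T^\Gamma)$, then $\mathcal L_\lambda$ is trivial on the unique closed point of $\mathcal Y$. A generator lifts to a section because $\hat M$ is reductive, and this section vanishes nowhere. Thus $\mathcal L_\lambda$ only depends on the image of $\lambda$ in $X$. We let $\tau_\lambda$ be its action, and (1) follows.

It is enough to prove (2) for $G$-dominant $\lambda\in X_*(T)$. Let $V$ be the irreducible representation of $\hat G$ with extremal weight $\lambda$. No other weight of $V$ takes the value $\lambda(t)$ on $t$. Hence for both $M$ and $M'$, the functor $\tau_\lambda$ is the generalized eigenspace of ${\rm Fr}$ on $T_V$ for the eigenvalue $\lambda(t)$. This eigenvalue occurs in only one graded piece of the filtration of Lemma \ref{lemfil}, and there the eigenspace is $\Eis_P\circ\tau_\lambda$.
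\end{proof}

We record three consequences of (1). The functor $\tau_\lambda$ maps sheaves on $\Bun_M^m$ to sheaves on $\Bun_M^{m+\lambda}$. If $\lambda$ comes from a central cocharacter of $M$, then $\tau_\lambda$ is induced by twisting $M$-bundles with the corresponding bundle for the center. Finally, the stalk of $\tau_\lambda A$ at a given point has a finite filtration by the stalks of the $\tau_\lambda i_{b!}i_b^*A$. Only those $b$ contribute whose polygon has distance at most a constant, depending on $\lambda$, from that of the given point.

\section{The semistable locus}

In this section $L$ is a standard Levi subgroup. For $m\in X$ let $\C_L(m)$ be the local system $\delta_{P_L}^{-1/2}$ on $\Bun_L^m$. Let $\one_L(m)\to\C_L(m)$ be the extension by zero of its restriction to the semistable stratum.

\begin{lemma}\label{lemconst}
The sheaves $\C_L(m)$ and $\one_L(m)$ lie in $\D_L$. Let $\lambda\in X$.
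\begin{enumerate}
\item We have $\tau_\lambda\C_L(m)\cong\C_L(m+\lambda)[-\langle2\rho_L,\lambda\rangle]$.
\item Let $\zeta$ be the Harder--Narasimhan vector of a point of $\Bun_L^{m+\lambda}$. Assume that $\zeta_\alpha\leq\av_L(m)_\alpha+\lambda_\alpha$ for all $\alpha\in\Delta_L$, or that $m=0$ and $\zeta_\alpha<1+\lambda_\alpha$ for all $\alpha\in\Delta_L$. Then $\tau_\lambda\one_L(m)\to\tau_\lambda\C_L(m)$ is an isomorphism at this point.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a stratum $b$ of $\Bun_L^m$. Let $\eta$ be its Harder--Narasimhan vector, and let $M$ be the centralizer of $\eta$ in $L$. By \eqref{eqeis},
\begin{equation}\label{eqstr}
i_{b!}i_b^*\C_L(m)\cong\Eis_{P_M\cap L}\bigl(\one_M(\fl\eta)\bigr)[\langle2\rho_L,\eta\rangle].
\end{equation}
There are strata with $M=T$, and for these the right hand side lies in $\D_L$. Since $\End(\C_L(m))=\Lambda$, the ideal $\mathfrak m$ kills $\C_L(m)$, and hence also $\one_L(m)$.

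For (1) recall that the Hecke stack is stratified by iterated affine bundles over flag bundles, on which the Satake sheaves have constant cohomology. Thus $T_V\C_L(m)$ is on each component a finite successive extension of shifts of $\C_L$. Since $\End(\C_L(m+\lambda))$ is a field, the successive extensions of $\C_L(m+\lambda)$ are stable under kernels and cokernels. Hence the cohomology sheaves of the summand $\tau_\lambda\C_L(m)$ are such extensions, and it is enough to compute one stalk. We take the stalk at a $T$-bundle of very dominant degree $\eta_0+\lambda$. Only strata with $M=T$ and very dominant $\eta$ contribute. By Proposition \ref{proptau} and \eqref{eqeis}, $\tau_\lambda$ maps the sheaf \eqref{eqstr} for $\eta$ to the one for $\eta+\lambda$, shifted by $-\langle2\rho_L,\lambda\rangle$. Thus the stalk is one-dimensional and lies in degree $\langle2\rho_L,\lambda\rangle$.

For (2) let $b$ be unstable, and choose $\alpha\in\Delta_L\setminus\Delta_M$. We have $\eta\geq\av_L(m)$ and $\langle\alpha,\eta-\av_L(m)\rangle>0$, hence $\eta_\alpha>\av_L(m)_\alpha$. If $m=0$, then $\eta_\alpha$ is an integer, so $\eta_\alpha\geq1$. In both cases $\eta_\alpha+\lambda_\alpha>\zeta_\alpha$. The translate of \eqref{eqstr} is the Eisenstein series of a sheaf on $\Bun_M^{\fl\eta+\lambda}$. By \eqref{eqhn}, its stalk at the given point vanishes.
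\end{proof}

We now introduce the translates of the Steinberg representation on the trivial bundle. For $m\in X$ let
$$S_L(m)=\tau_m\,j_{1!}u_\emptyset\in\D_L,\qquad S(m)=S_G(m).$$

\begin{thm}\label{thmkey}
\begin{enumerate}
\item Let $\alpha\in\Delta_L$ and $K\subseteq\Delta_L\setminus\{\alpha\}$. Then $\tau_{e_\alpha}j_{1!}u_K[1]\cong j_{1!}u_{K\cup\{\alpha\}}$.
\item Let $\xi$ be a polygon with $N=N_\xi\subseteq\Delta_L$ and $L\subseteq L_\xi$. For $K\subseteq\Delta_L\setminus N$ we have
$$j_{\xi!}u_K\cong\tau_{\fl\xi}\,j_{1!}u_{K\cup N}[-|N|]\cong S_L(\ce\xi+e_K)[|K|].$$
\end{enumerate}
\end{thm}
\begin{proof}
The second isomorphism in (2) follows from (1). We prove the other assertions in three steps.

\smallskip\noindent{\it Step 1. Reduction to the smallest Levi subgroups.}
Let $P$ be a maximal parabolic subgroup of some $J_\xi^L$ with standard Levi factor, and let $u$ be one of the representations $u_K$ of this factor. By Lemma \ref{lemst}, there is up to scalars a unique non-zero map $\ind_Pu\to\ind_{\bar P}u$. Its kernel and cokernel are both isomorphic to the socle $v$ of $\ind_Pu$. Up to a common twist, all these representations come from the adjoint group, where ${\rm Ext}^2(v,v)=0$. Hence the cone of the map is $v\oplus v[1]$.

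Let $\Phi$ be the equivalence $\tau_{e_\alpha}[1]$ in case (1), and $\tau_{\fl\xi}[-|N|]$ in case (2). Assume that $\Delta_L$ contains a root $\beta\neq\alpha$, respectively $\beta\notin N$. Let $P$ be either of the two parabolic subgroups of $L$ whose Levi factor has simple roots $\Delta_L\setminus\{\beta\}$. By induction, $\Phi$ maps each relevant $u$ on this factor to the asserted representation $u'$. By Proposition \ref{proptau}(2) and \eqref{eqeis}, it maps $\ind_Pu$ to $\ind_Pu'$ and $\ind_{\bar P}u$ to $\ind_{\bar P}u'$, all extended by zero. Taking cones, we obtain $\Phi(v)\oplus\Phi(v)[1]\cong v'\oplus v'[1]$, where $v'$ is the socle of $\ind_Pu'$. Thus $\Phi(v)\cong v'$. By Lemma \ref{lemst}(2), these isomorphisms for all $u$ and both choices of $P$ are the assertion for $L$.

\smallskip\noindent{\it Step 2. Assertion (1) for $\Delta_L=\{\alpha\}$.}
Let $B_L=B\cap L$, and let $b\in B(L)$ be induced by the $T$-bundle of degree $e_\alpha$. The only element below $b$ is the trivial one. The non-zero map $\ind_{\bar B_L}\chi\to\ind_{B_L}\chi$ has cone $u_\emptyset\oplus u_\emptyset[1]$. By \eqref{eqeis}, its translate by $e_\alpha$ is a non-zero map $i_{b\sharp}^\ren\chi\to i_{b!}^\ren\chi$. By adjunction, such a map is an isomorphism at $b$. Therefore $S_L(e_\alpha)$ is supported on the trivial bundle.

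Translating $0\to u_{\{\alpha\}}\to\ind_{B_L}\chi\to u_\emptyset\to0$ gives a triangle
$$\tau_{e_\alpha}\one_L(0)\to i_{b!}^\ren\chi\to S_L(e_\alpha).$$
By Lemma \ref{lemconst} we have $j_1^*\tau_{e_\alpha}\one_L(0)\cong u_{\{\alpha\}}[-2]$. Hence $j_1^*S_L(e_\alpha)\cong u_{\{\alpha\}}[-1]$.

\smallskip\noindent{\it Step 3. Assertion (2) for $\Delta_L=N$.}
Let $\lambda=\fl\xi$. By Lemma \ref{lemcomb}, $\langle2\rho_L,\lambda\rangle=\langle2\rho,\lambda-\xi\rangle=-|N|$. Thus Lemma \ref{lemconst}(1) gives non-zero maps
$$A:=\tau_\lambda\one_L(0)[-|N|]\longrightarrow\C_L(\lambda)\longleftarrow\one_L(\lambda)=:A'.$$
We have to show that $A\cong A'$. Since $\xi_\alpha<1+\lambda_\alpha$, the left map is an isomorphism on the semistable stratum, by Lemma \ref{lemconst}(2). Hence the right map factors through the left one. Since $\xi-\lambda\geq0$, the same lemma shows that the translate of the right map by $-\lambda$ is an isomorphism at the trivial bundle. Hence the left map factors through the right one. The two compositions are non-zero endomorphisms of $A$ and of $A'$. As $\End(A)=\End(A')=\Lambda$, they are isomorphisms.
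\end{proof}

Let $P$ be any parabolic subgroup of $G$ with Levi factor $L$. By the theorem and Lemma \ref{lemst}(2),
\begin{equation}\label{eqcube}
\begin{gathered}
\Eis_PS_L(m)\cong\tau_mj_{1!}\ind_Pu_\emptyset\ \text{ has a filtration with graded pieces}\\
S(m+e_E)[|E|],\ \text{ one for each }E\subseteq\Delta\setminus\Delta_L.
\end{gathered}
\end{equation}

\begin{cor}\label{corapprox}
Let $m\in X$ and $\xi=\av_L(m)$. There is a morphism
$$S_L(m)[\langle2\rho,m-\xi\rangle-|\Delta_L|]\longrightarrow\C_L(m)$$
which is an isomorphism at all points whose Harder--Narasimhan vector $\zeta$ satisfies $\zeta_\alpha<m_\alpha$ for all $\alpha\in\Delta_L$. If $m=\fl\xi+e_{\Delta_L}$, its source is isomorphic to $\one_L(m)$.
\end{cor}
\begin{proof}
By Theorem \ref{thmkey}(1), $\one_L(0)\cong S_L(e_{\Delta_L})[|\Delta_L|]$. We translate $\one_L(0)\to\C_L(0)$ by $m-e_{\Delta_L}$ and apply Lemma \ref{lemconst}. The last assertion is Theorem \ref{thmkey}(2) for $K=\Delta_L\setminus N$.
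\end{proof}

\begin{cor}\label{cortriv}
Let $m\in\bigoplus\Z e_\alpha$ and $K=\{\alpha\mid m_\alpha>0\}$. Then
$$j_1^*S(m)\cong u_K\bigl[-\textstyle\sum_\alpha h(m_\alpha)\bigr].$$
\end{cor}
\begin{proof}
If all $m_\alpha$ lie in $\{0,1\}$, this is Theorem \ref{thmkey}(1). For $\Delta_L=\Delta\setminus\{\alpha\}$, the filtrations \eqref{eqcube} are triangles
\begin{gather*}
S(m+e_\alpha)[1]\to\Eis_{P_L}S_L(m)\to S(m),\\
S(m)\to\Eis_{\bar P_L}S_L(m)\to S(m+e_\alpha)[1].
\end{gather*}
By \eqref{eqhn}, the first middle term vanishes at the trivial bundle if $m_\alpha>0$, and the second does if $m_\alpha<0$. Thus $j_1^*S(m+e_\alpha)$ is isomorphic to $j_1^*S(m)[-2]$ in the first case, and to $j_1^*S(m)$ in the second. Since $h(n)=2n-1$ for integers $n>0$, the assertion follows by induction.
\end{proof}

\section{Stalks and costalks}

Let $\mathcal S\subset\D_G$ be the triangulated subcategory generated by the $S(m)$. It is stable under all $\tau_\lambda$. We first show that only the representations $\sigma_{\xi,K}$ occur in the stalks and costalks of its objects. This needs an argument, because we do not assume a classification of the representations with Fargues--Scholze parameter $\varphi$.

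Let $\xi$ be a polygon and $b$ the associated point. By \eqref{eqeis} and transitivity,
\begin{equation}\label{eqstd}
i_{b!}^\ren\circ\ind_{Q_\xi}\cong\Eis_{Q_\xi U_\xi}\circ j_{\xi!},\qquad i_{b\sharp}^\ren\circ\ind_{Q_\xi}\cong\Eis_{Q_\xi\bar U_\xi}\circ j_{\xi!}.
\end{equation}
By Theorem \ref{thmkey}(2) and \eqref{eqcube}, both $i_{b!}^\ren\sigma_{\xi,K}$ and $i_{b\sharp}^\ren\sigma_{\xi,K}$ are therefore filtered by shifts of the sheaves
\begin{equation}\label{eqpieces}
S(\ce\xi+e_K+e_E),\qquad E\subseteq\Delta\setminus\Delta_{L_\xi},
\end{equation}
each occurring once.

\begin{prop}\label{propgen}
Let $A\in\mathcal S$ and $b\in B(G)$. Then $i_b^{*\ren}A$ and $i_b^{!\ren}A$ are bounded with cohomology of finite length, and all constituents are of the form $\sigma_{\xi,K}$.
\end{prop}
\begin{proof}
For the stalks it is enough to show that $\mathcal S$ is generated by the sheaves $i_{b!}^\ren\sigma_{\xi,K}$. We use an induction on the distance from the origin, in the style of \cite{SV}. For $m\in X$ consider the box defined by $m_\alpha-1\leq x_\alpha\leq m_\alpha$ for all $\alpha$. Its point $\xi$ of minimal norm is characterized by $\xi_\alpha=m_\alpha-1$ at all peaks and $\xi_\alpha=m_\alpha$ at all valleys. Thus $\xi$ is a polygon, and $m=\ce\xi+e_K+e_E$, where $K\subseteq I_\xi$ and $E$ is the set of peaks. For every other $E$ in \eqref{eqpieces}, the corresponding box contains $\xi$, but $\xi$ is not its point of minimal norm. Since the polygons form a discrete set, the claim follows by induction on the norm of $\xi$.

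In particular, $A$ is compact and ULA. Hence so is $i_b^{!\ren}A$, which means that it is bounded with cohomology of finite length. Assume that it has a constituent not of the form $\sigma_{\xi,K}$. We decompose by cuspidal support and use Lemma \ref{lemrod}. This gives an irreducible $\sigma$, not of this form, with $\RHom(i_{b!}^\ren\sigma,A)\neq0$. Write $i_{b!}^\ren\sigma=\Eis_P(j_!\sigma)$, where $j$ is a semistable stratum of $\Bun_M$ with strictly $P$-dominant slope vector $x$.

By Lemma \ref{lemfil}, the parameter of $j_!\sigma$ is conjugate to $\varphi$ by some $g\in\hat G$. Choose a $\Gamma$-invariant cocharacter $z$ of $\hat T$ with centralizer $\hat M$. Then $gzg^{-1}$ centralizes $\varphi$. It is thus a $\Gamma$-invariant cocharacter of $\hat T$, and so equal to $wz$ for some $w\in W$. Lifting $w$ to $\hat G^\Gamma$ we have $g\in w\hat M$. After conjugating $(M,P,\sigma)$ by $w$, we may thus assume that $j_!\sigma\in\D_M$.

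Choose a central cocharacter $\lambda$ of $M$, defined over $F$, such that $x+\lambda$ is strictly $\bar P$-dominant. Then $\tau_\lambda\Eis_P(j_!\sigma)\cong i_{b''\sharp}^\ren\sigma$ for a point $b''$ with $G_{b''}=G_b$. Hence $\RHom(\sigma,i_{b''}^{*\ren}\tau_\lambda A)\neq0$. By the first part, $\sigma\cong\sigma_{\xi'',K}$ for a polygon $\xi''=w'(x+\lambda)$ with $w'\in W$. Now $w'\lambda$ lies in $X$ and is central in $M_{\xi''}$, which is also the centralizer of $\xi=w'x$. Thus $\xi$ is a polygon for $b$ with the same groups $L_\xi$, $J_\xi$ and $Q_\xi$ as $\xi''$. Hence $\sigma\cong\sigma_{\xi,K}$, a contradiction.
\end{proof}

By the proposition and Lemma \ref{lemrod}, there are exact functors $\Psi_\xi^!,\Psi_\xi^*:\mathcal S\to\mathcal B_\xi$ with
$$i_b^{!\ren}A\cong\bigoplus_\xi\ind_{Q_\xi}\Psi_\xi^!(A),\qquad i_b^{*\ren}A\cong\bigoplus_\xi\ind_{Q_\xi}\Psi_\xi^*(A),$$
where $\xi$ runs through the polygons associated with $b$. By \eqref{eqstd}, for $v\in\mathcal B_\xi$ we have
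\begin{equation}\label{eqpsi}
\RHom(v,\Psi_\xi^!A)\cong\RHom(\Eis_{Q_\xi U_\xi}j_{\xi!}v,A),
\end{equation}
and similarly for $\Psi_\xi^*$ with $\bar U_\xi$ in place of $U_\xi$.

For the rest of this section we fix a polygon $\xi$. For $m$ in its coset let
$$K_m=\{\alpha\in\Delta\mid m_\alpha>\xi_\alpha\},\qquad d_m=\sum_\alpha h(m_\alpha-\xi_\alpha).$$

\begin{prop}\label{propS}
If $K_m$ contains all valleys of $\xi$ and none of its peaks, then $\Psi_\xi^!S(m)\cong u_{K_m\cap I_\xi}[-d_m]$. Otherwise $\Psi_\xi^!S(m)=0$. The same holds for $\Psi_\xi^*$ with peaks and valleys interchanged.
\end{prop}
\begin{proof}
Let $L=L_\xi$, $N=N_\xi$, $\lambda=\fl\xi$ and $P=Q_\xi U_\xi$. By Theorem \ref{thmkey}(2), we have $\tau_{-\lambda}j_{\xi!}[|N|]\cong j_{1!}\Phi$ for a fully faithful functor $\Phi:\mathcal B_\xi\to D(L(F))$ with $\Phi(u_K)\cong u_{K\cup N}$. We translate \eqref{eqpsi} by $-\lambda$. Corollary \ref{cortriv} and Bernstein's second adjunction give
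\begin{align*}
\RHom(v,\Psi_\xi^!S(m))&\cong\RHom(\ind_P\Phi v,\,j_1^*S(m-\lambda))[|N|]\\
&\cong\RHom(\Phi v,\,r_{\bar P}u_{K_m})\bigl[|N|-\textstyle\sum h(m_\alpha-\lambda_\alpha)\bigr].
\end{align*}
The set $\bar P^+$ consists of the valleys of $\xi$. By Lemma \ref{lemst}(1), the last term vanishes unless the stated condition holds. In that case we may replace $r_{\bar P}u_{K_m}$ by $u_{K_m\cap\Delta_L}$.

Let $K\subseteq\Delta_L$ and $\alpha\in N\setminus K$. Let $P'$ be the standard maximal parabolic subgroup of $L$ omitting $\alpha$. We have an exact sequence
$$0\to u_K\to\ind_{\bar P'}u_K\to u_{K\cup\{\alpha\}}\to0.$$
By Lemma \ref{lemst}(1), $\RHom(u_{K'},\ind_{\bar P'}u_K)=0$ if $\alpha\in K'$. Thus $\RHom(\Phi v,-)$ inverts the map $u_{K\cup\{\alpha\}}[-1]\to u_K$. We may therefore replace $u_{K_m\cap\Delta_L}$ by $\Phi(u_{K_m\cap I_\xi})[-|N\setminus K_m|]$. By the Yoneda lemma, $\Psi_\xi^!S(m)$ is $u_{K_m\cap I_\xi}$ placed in degree
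$$\sum_\alpha h(m_\alpha-\lambda_\alpha)-|N\cap K_m|=d_m.$$
For $\Psi_\xi^*$ we take $P=Q_\xi\bar U_\xi$. Then $\bar P^+$ consists of the peaks.
\end{proof}

\begin{prop}\label{propEis}
Let $L$ be any standard Levi subgroup, let $R=\Delta\setminus\Delta_L$, and let $A=\Eis_{\bar P_L}S_L(m)$. Let $R_0=\{\alpha\in R\mid m_\alpha=\xi_\alpha\}$ and $k=|R\setminus R_0|$. Then $\Psi_\xi^!A=0$ unless
\begin{enumerate}
\item[(i)] $\xi_\alpha\leq m_\alpha$ for all $\alpha\in R$, and
\item[(ii)] $K_m$ contains all valleys of $\xi$ outside $R_0$, and none of its peaks.
\end{enumerate}
If (i) and (ii) hold, then $H^{d_m+j}(\Psi_\xi^!A)\cong u\otimes\bigwedge^j(\Lambda^k)$ for all $j\in\Z$. Here $u$ has socle $u_{K_m\cap I_\xi}$, and its constituents are the $u_E$ with $K_m\cap I_\xi\subseteq E\subseteq(K_m\cup R_0)\cap I_\xi$, each occurring once. The same holds for $\Psi_\xi^*$ with peaks and valleys interchanged.
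\end{prop}
\begin{proof}
Let $a\in X$ with $a_\alpha>m_\alpha$ for some $\alpha\in R$. Then
$$\RHom(S(a),A)\cong\RHom(u_\emptyset,\,j_1^*\Eis_{\bar P_L}S_L(m-a))=0,$$
because the trivial bundle has no reduction to $\bar P_L$ of this degree. By \eqref{eqpieces} and \eqref{eqpsi}, it follows that $\Psi_\xi^!A=0$ if (i) fails. It also follows that
\begin{equation}\label{eqsoc}
\RHom(u_E,\Psi_\xi^!A)=0\quad\text{if }E\cap R_0\neq\emptyset.
\end{equation}
From now on we assume (i).

We first consider the case $R=R_0$. For $E\subseteq R$ we then have $K_{m+e_E}=K_m\sqcup E$ and $d_{m+e_E}=d_m+|E|$. By Proposition \ref{propS}, all graded pieces of \eqref{eqcube} contribute in degree $d_m$. The piece for $E$ contributes if and only if (ii) holds and $E$ contains all valleys in $R_0$ and no peak. Thus $\Psi_\xi^!A$ is concentrated in degree $d_m$ and has the asserted constituents. By \eqref{eqsoc} it has the asserted socle. By Lemma \ref{lemst}(3), these properties determine $u$.

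In general let $L'\supseteq L$ be the standard Levi subgroup with simple roots $\Delta\setminus R_0$. Consider the representation $\ind_{\bar P_L\cap L'}u_\emptyset$ of $L'(F)$. By Lemma \ref{lemst}(2) and induction in stages, it has for each $E\subseteq R\setminus R_0$ a subrepresentation whose constituents are the $u_{E'}$ with $E'\subseteq E$. The sums of these for $|E|\leq j$ form an increasing filtration. It induces an increasing filtration of $A$ with
$${\rm gr}_jA\cong\bigoplus_{E\subseteq R\setminus R_0,\ |E|=j}\Eis_{\bar P_{L'}}S_{L'}(m+e_E)[j].$$
Here $K_{m+e_E}=K_m$ and $d_{m+e_E}=d_m+2j$. By the first case, $\Psi_\xi^!{\rm gr}_jA$ vanishes if (ii) fails. Otherwise it is a sum of $\binom kj$ copies of $u$ in degree $d_m+j$. This degree increases with $j$, so all connecting maps in cohomology vanish. The proof for $\Psi_\xi^*$ is the same.
\end{proof}

\section{The singularities of Newton strata}

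\subsection{Duality}
Let $L$ be a standard Levi subgroup, and let $R=\Delta\setminus\Delta_L$. We apply the preceding sections with $\bar B$ in place of $B$, and mark the resulting objects with a bar. This changes the sign of $\rho$ and of all coordinates, and it interchanges peaks and valleys. The polygons and the groups $L_\xi$ and $J_\xi$ are unchanged. Since $(r_P\sigma)^\vee\cong r_{\bar P}(\sigma^\vee)$, Lemma \ref{lemst}(1) shows that $\bar u_K^\vee\cong u_K$. For $n\in X$ let
$$Y_n=\DD\bigl(\Eis_{P_L}\bar S_L(n)\bigr)[\langle2\rho,n\rangle+|\Delta_L|].$$
In this formula and below, $\rho$, coordinates, peaks and valleys refer to $B$.

\begin{prop}\label{propY}
Let $b'$ be a point of $\Bun_G^n$ with polygon $\nu'$. For a polygon $\xi\in W\nu'$ let $R_0=\{\alpha\in R\mid\xi_\alpha=n_\alpha\}$ and $k=|R\setminus R_0|$. Let $K=\{\alpha\in I_\xi\mid\xi_\alpha>n_\alpha\}$ and $K'=K\cup(R_0\cap I_\xi)$. Then the cohomology of $i_{b'}^*Y_n$ is a direct sum over those $\xi$ for which
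\begin{enumerate}
\item[(i)] $\xi_\alpha\geq n_\alpha$ for all $\alpha\in R$, and
\item[(ii)] $\xi_\alpha>n_\alpha$ at all peaks outside $R_0$, and $\xi_\alpha\leq n_\alpha$ at all valleys.
\end{enumerate}
The summand for $\xi$ consists of $\Ind_{Q_\xi}^{G_{b'}(F)}(v_K^{K'}\otimes|\gamma_\xi|)\otimes\bigwedge^j(\Lambda^k)$ in degree
$$\langle2\rho,\nu'-\xi\rangle-\sum_{\alpha\notin R}h(n_\alpha+1-\xi_\alpha)+j,\qquad0\leq j\leq k.$$
The same holds for $i_{b'}^!Y_n$ with peaks and valleys interchanged.
\end{prop}
\begin{proof}
We dualize Proposition \ref{propEis} for $\bar B$. Its conditions become (i) and (ii). The dual of the representation called $u$ there has cosocle $u_K$ and the same constituents as $u_K^{K'}$. By Lemma \ref{lemst}, it is isomorphic to $u_K^{K'}$.

For $\bar B$ the induction is from $\bar Q_\xi$. By Lemma \ref{lemrod}, the inductions of $u_K^{K'}$ from $Q_\xi$ and from $\bar Q_\xi$ have the same irreducible cosocle and the same constituents. They are thus isomorphic, by the argument for Lemma \ref{lemst}(3). Undoing the renormalization of the stalk gives the asserted representation, because
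$$\delta_{P_\xi}^{1/2}\,\delta_{Q_\xi}^{1/2}\,\delta_{P_{L_\xi}}^{-1/2}=|\gamma_\xi|.$$

It remains to compute the degrees. Let $d=\sum_\alpha h(\xi_\alpha-n_\alpha)$. After replacing $j$ by $k-j$, the summand lies in the degrees
$$\langle2\rho,\nu'\rangle-\langle2\rho,n\rangle-|\Delta_L|-d-k+j.$$
For all real $t$ we have $h(t)-h(1-t)=\fl t+\ce t-1$. Together with Lemma \ref{lemcomb}(2), this gives
$$d=\langle2\rho,\xi-n\rangle-|\Delta|+\sum_{\alpha\in\Delta}h(n_\alpha+1-\xi_\alpha).$$
By (i), the terms with $\alpha\in R$ in the last sum add up to $|R_0|$. Since $|\Delta|=|\Delta_L|+|R_0|+k$, the formula follows.
\end{proof}

Now let $b$ have polygon $\nu$. Let $L=L_\nu$, so that $R$ is the set of peaks of $\nu$. The sheaf $\bar\C_L(\fl\nu)$ is the local system $\delta_{P_L}^{1/2}$. By Section \ref{secsheaves},
$$i_{b*}\Lambda\cong\DD\bigl(\Eis_{P_L}\bar\one_L(\fl\nu)\bigr)[d_b],\qquad\mathfrak p_*\Lambda\cong\DD\bigl(\Eis_{P_L}\bar\C_L(\fl\nu)\bigr)[d_b].$$

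\begin{lemma}\label{lemY}
Let $n$ be an element of the coset of $b$ with $n_\alpha=\nu_\alpha$ for all $\alpha\in R$.
\begin{enumerate}
\item If $n_\alpha=\ce{\nu_\alpha}-1$ for all $\alpha\notin R$, then $Y_n\cong i_{b*}\Lambda$.
\item Let $\mathcal U\subset\Bun_G$ be quasi-compact and open. If the $n_\alpha$ for $\alpha\notin R$ are sufficiently negative, then $Y_n$ and $\mathfrak p_*\Lambda$ are isomorphic on $\mathcal U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\av_L(n)=\nu$. Corollary \ref{corapprox} for $\bar B$ gives a morphism
$$\bar S_L(n)[\langle2\rho,\nu-n\rangle-|\Delta_L|]\to\bar\C_L(\fl\nu).$$
In case (1) its source is $\bar\one_L(\fl\nu)$, which proves the assertion. For (2) consider a point of $\Bun_P^\nu$ above $\mathcal U$, and refine it by the canonical reduction of its $L$-bundle. By \eqref{eqhn}, this $L$-bundle lies in a fixed quasi-compact open substack of $\Bun_L$. On this substack the morphism is an isomorphism if the $n_\alpha$ are sufficiently negative.
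\end{proof}

\subsection{Links and intersection complexes}

\begin{proof}[Proof of Theorem \ref{thm1}]
We apply Proposition \ref{propY} to the element $n$ of Lemma \ref{lemY}(1). If $\alpha\notin R$ and $\xi_\alpha$ is integral, then $\xi_\alpha>n_\alpha$ is equivalent to $\xi_\alpha\geq\nu_\alpha$. Thus (i) and (ii) say that $\xi$ is adapted to $\nu$, and $K$, $K'$ and $k$ are as in the introduction. For $\alpha\in R$ we have $h(\ce{\nu_\alpha}-\xi_\alpha)=0$. Hence the degree is $d(\xi)+j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We compute the stalks and costalks of $\mathfrak p_*\Lambda$ using Lemma \ref{lemY}(2) and Proposition \ref{propY}. For a polygon satisfying (i), we now have $\xi_\alpha>n_\alpha$ if and only if $\alpha\notin R_0$. Its summand lies in the degrees $\langle2\rho,\nu'-\xi\rangle+j$ with $0\leq j\leq k$.

\smallskip\noindent{\it Step 1. The stalks.}
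A polygon contributes to $i_{b'}^*\mathfrak p_*\Lambda$ if and only if it satisfies (i) and all its valleys lie in $R_0$. Then $\langle\alpha,\xi-\nu\rangle\geq0$ for $\alpha\notin R$, so $\xi\geq\nu$ by Lemma \ref{lemcomb}(1), and $\xi$ is adapted to $\nu$. Conversely, an adapted polygon $\xi\geq\nu$ has all its valleys in $R_0$. For these polygons $K'=I_\xi$ and $K=I_\xi\setminus R_0$, as in the definition of $\pi_\xi$. Thus the stalks of $\mathfrak p_*\Lambda$ are given by the formula of the theorem. In particular, they vanish unless $b'\geq b$, and the stalk at $b$ is $\Lambda$.

To identify $\mathfrak p_*\Lambda$ with $\IC_b$, it remains to show for $b'\neq b$ that the stalk lies in degrees less than $\langle2\rho,\nu'-\nu\rangle$, and the costalk in degrees greater than this number.

\smallskip\noindent{\it Step 2. The bound for the stalks.}
Let $\xi\neq\nu$ be as in Step 1. We have to show that $k<\langle2\rho,\xi-\nu\rangle$. By Lemma \ref{lemcomb}(2),
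$$\langle2\rho,\xi-\nu\rangle=\sum_\alpha\bigl(\fl{\xi_\alpha}-\fl{\nu_\alpha}+\ce{\xi_\alpha}-\ce{\nu_\alpha}\bigr).$$
All summands are non-negative, and those for $\alpha\in R\setminus R_0$ are at least $1$. Since $(\xi-\nu,\xi-\nu)>0$, there is an $\alpha$ with $\xi_\alpha>\nu_\alpha$ and $\langle\alpha,\xi\rangle>\langle\alpha,\nu\rangle\geq0$. It is a peak of $\xi$, so $\xi_\alpha$ is integral. Its summand is therefore at least $2$ if $\alpha\in R$, and at least $1$ otherwise. This proves the strict inequality.

\smallskip\noindent{\it Step 3. The bound for the costalks.}
A polygon contributes to $i_{b'}^!\mathfrak p_*\Lambda$ if and only if it satisfies (i) and all its peaks lie in $R_0$. Then $\langle\alpha,\nu-\xi\rangle\geq0$ for $\alpha\notin R_0$, and $\nu_\alpha=\xi_\alpha$ for $\alpha\in R_0$. By Lemma \ref{lemcomb}(1), $\xi\leq\nu$. For $\xi\neq\nu$ we obtain $\langle2\rho,\nu'-\xi\rangle>\langle2\rho,\nu'-\nu\rangle$, as required.
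\end{proof}

\begin{proof}[Proof of Corollary \ref{corsm}]
The polygon $\nu'$ contributes $C^\infty(G_{b'}(F)/Q_K,\Lambda)\otimes\bigwedge^*(\Lambda^{k})$ with $K=I_{\nu'}\setminus R_0$. This is one-dimensional if and only if $R=R_0$ and $R\cap I_{\nu'}=\emptyset$, which is the stated condition.

Assume that it holds, and let $\xi$ be any polygon that contributes. From $\nu\leq\xi\leq\nu'$ we see that $\nu'-\xi$ is a non-negative combination of the $e_\alpha$ with $\alpha\notin R$. None of these $\alpha$ is a valley of $\xi$, so $(\xi,\nu'-\xi)\geq0$. Since $\xi$ and $\nu'$ have the same norm, this implies $\xi=\nu'$.
\end{proof}

\subsection{Closed Newton strata in the $B_{\rm dR}^+$-Grassmannian}

\begin{proof}[Proof of Theorem \ref{thm3}]
In the convention of \cite[3.1]{Vie}, a modification of type $\mu$ raises the degree by $\mu$. Let $V$ be the dual of $V_\mu$. By proper base change, $IH^*(\mu,b_0,b)$ is the cohomology of
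$$i_{b_0}^*T_V\IC_b[-\langle2\rho,\mu\rangle].$$
This only depends on the restriction of $\IC_b$ to a quasi-compact open substack. By Theorem \ref{thm2}, we may thus replace $\IC_b$ by $Y_n$ with $n$ as in Lemma \ref{lemY}(2). The Satake sheaf of $V$ is Verdier self-dual, so $T_V$ commutes with $\DD$, see \cite[IX.2.2]{FS}. Proposition \ref{proptau} for $\bar B$ now gives
$$T_VY_n\cong\bigoplus_\lambda V_\mu(\lambda)\otimes Y_{n-\lambda}[\langle2\rho,\lambda\rangle].$$

We apply Proposition \ref{propY} to $Y_{n-\lambda}$ at the point $b_0$. The only polygon is $\xi=0$, which has no peaks or valleys, and $J_\xi=G_{b_0}(F)$. Condition (i) says that $\lambda_\alpha\geq\nu_\alpha$ for all $\alpha\in R$, and $R_0$ is the set where equality holds. Since the $n_\alpha$ with $\alpha\notin R$ are very negative, we have $K'=I_\xi$ and $K=I_\xi\setminus R_0$, and the sum in the formula for the degree vanishes. Thus
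$$H^j(i_{b_0}^*Y_{n-\lambda})\cong C^\infty(G_{b_0}(F)/Q(\lambda),\Lambda)\otimes\textstyle\bigwedge^j\bigl(\Lambda^{k(\lambda)}\bigr)$$
for these $\lambda$, and the stalk vanishes for all others. The theorem follows.
\end{proof}

\begin{thebibliography}{GHILZ}
\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem[Cas]{Cas} W. Casselman, \emph{The unramified principal series of $p$-adic groups I. The spherical function}, Compositio Math. 40 (1980).
\bibitem[Far]{Far} L. Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. 156 (2020).
\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
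\bibitem[GHILZ]{GHILZ} I. Gleason, L. Hamann, A. Ivanov, J. Louren\c{c}o and K. Zou, \emph{On the schematic and analytic constructions of the local Langlands category}, arXiv:2606.02799.
\bibitem[GHM]{GHM} M. Goresky, G. Harder and R. MacPherson, \emph{Weighted cohomology}, Invent. Math. 116 (1994).
\bibitem[Ham]{Ham} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.
\bibitem[Han]{Han} D. Hansen, \emph{Beijing notes on the categorical local Langlands conjecture}, arXiv:2310.04533.
\bibitem[Hel]{Hel} E. Hellmann, \emph{On the derived category of the Iwahori--Hecke algebra}, Compos. Math. 159 (2023).
\bibitem[HHS]{HHS} L. Hamann, D. Hansen and P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem[HI]{HI} L. Hamann and N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, arXiv:2401.06342.
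\bibitem[Ngu]{Ngu} K. H. Nguyen, \emph{On categorical local Langlands program for $\GL_n$}, arXiv:2309.16505.
\bibitem[Or1]{Or1} S. Orlik, \emph{The cohomology of period domains for reductive groups over local fields}, Invent. Math. 162 (2005).
\bibitem[Or2]{Or2} S. Orlik, \emph{On extensions of generalized Steinberg representations}, J. Algebra 293 (2005).
\bibitem[Rod]{Rod} F. Rodier, \emph{D\'ecomposition de la s\'erie principale des groupes r\'eductifs $p$-adiques}, Lecture Notes in Math. 880, Springer, 1981.
\bibitem[Sch]{Sch} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem[SV]{SV} \v{S}. \v{S}penko and M. Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017).
\bibitem[Vie]{Vie} E. Viehmann, \emph{On Newton strata in the $B_{\rm dR}^+$-Grassmannian}, Duke Math. J. 173 (2024).
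\bibitem[Zou]{Zou} K. Zou, \emph{Categorical local Langlands for $\GL_n$ for parameters of Langlands--Shahidi type with integral coefficients}, arXiv:2504.06499.
\end{thebibliography}

\end{document}
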